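\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}{Definition}
\newenvironment{proof}[1][Proof]{\noindent{\it #1.} }{\hfill$\Box$\medskip}
\begin{document}
\title{Uniform dispersion for the Fibonacci Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a dispersive estimate for the Fibonacci Hamiltonian. At every non-zero coupling, the $\ell^1\to\ell^\infty$ norm of the propagator tends to zero for large times, uniformly in the phase and without any averaging. In particular, all spectral measures, though singular continuous, have Fourier transforms that vanish at infinity. The method rests on the hierarchical partitions of the potential. They show that eigenfunctions from different parts of the spectrum are approximate copies of each other, at all sites at once. An explicit Birkhoff invariant of the trace map then shows that the scales of these parts cannot resonate.
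\end{abstract}

\section{Introduction}
The subject of this paper is the time evolution in the simplest model of a one-dimensional quasicrystal, the Fibonacci Hamiltonian. It acts in $\ell^2(\ZZ)$ by
\begin{equation}
H_{\lambda,\omega}u(n)=u(n+1)+u(n-1)+\lambda\,\omega(n)u(n).
\end{equation}
The coupling $\lambda$ is a non-zero real number. The sequence $\omega$ runs through the hull $\Omega$, the closure in $\{0,1\}^{\ZZ}$ of the sequences
$$\chi_{[1-\alpha,1)}(n\alpha+\theta \bmod 1),\qquad \alpha=\tfrac{\sqrt5-1}{2},\quad \theta\in[0,1).$$

The spectrum $\Sigma$ is a Cantor set of measure zero that does not depend on $\omega$ \cite{s1,s2}, and it is purely singular continuous for every $\omega$ \cite{dl1}. The spectral measures even obey uniform H\"older bounds \cite{dkl}. Hence return probabilities decay like a power after averaging over time \cite{last}, and much is known about time-averaged transport \cite{dgy}. These results leave open whether a wave packet can keep coming back. The Fourier transform of a singular continuous measure need not tend to zero, as the middle-third Cantor measure shows. The obstruction in that example is self-similarity, a feature that $\Sigma$ shares.

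The closest earlier result is due to Leclerc \cite{lec}. For small coupling he proved power decay of the Fourier transform of the density of states measure, that is, of the \emph{phase average} of the return amplitude $\langle\delta_0,e^{-itH_{\lambda,\omega}}\delta_0\rangle$. An average of complex numbers gives no bound on the individual terms. As far as we know, decay of the amplitude itself has not been established for any coupling or any phase. We prove it for all couplings and phases, and for all matrix elements at once.

\begin{theorem}\label{main}
For every $\lambda\neq0$ there are $C,\gamma>0$ such that for all $\omega\in\Omega$, all $n,n'\in\ZZ$ and all $|t|\ge3$,
$$\big|\langle\delta_{n'},e^{-itH_{\lambda,\omega}}\delta_n\rangle\big|\le C\,(\log\log|t|)^{-\gamma}.$$
\end{theorem}

\begin{theorem}\label{cons}
Let $\lambda\ne0$ and let $\psi\in\ell^2(\ZZ)$ be a unit vector. As $|t|\to\infty$, uniformly in $\omega\in\Omega$,
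$$\|e^{-itH_{\lambda,\omega}}\psi\|_\infty\to0,\qquad \langle\psi,e^{-itH_{\lambda,\omega}}\psi\rangle\to0,$$
and $\sum_n|n|^p|(e^{-itH_{\lambda,\omega}}\psi)(n)|^2\to\infty$ for each $p>0$. The Fourier transform of the density of states measure tends to zero as well.
\end{theorem}
We make no claim that the rate in Theorem \ref{main} is optimal. We do not obtain a power law.

Our starting point is the idea of Damanik and Lenz \cite{dl2} that estimates uniform in the phase come from partitioning the potential into standard words. They applied it to norms of transfer matrices. We apply it to Gram matrices of solutions, and then to the eigenfunctions. The argument has three steps.
\begin{itemize}
\item Use the partitions to write each eigenfunction, at each site, as a product of bounded matrices along an orbit of the trace map.
\item Deduce that pieces of the spectrum whose itineraries end in the same way carry the same dynamics, up to a change of the time scale.
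\item Show that many different time scales occur. Decay on average over time then turns into decay at every time.
\end{itemize}
The last step follows a principle known for self-similar and self-conformal measures \cite{ls,arw}. Those results do not cover the spectral measures here, whose weights are matrix products that vary with the level and the phase.

Section \ref{prel} collects known facts. Section \ref{part} contains the estimates that come from the partitions, and Section \ref{self} establishes the self-similarity of the eigenfunctions. Section \ref{scales} deals with the time scales. The theorems are proved in Section \ref{decay}.

\section{Preliminaries}\label{prel}
Conjugation by $(-1)^n$ turns $H_{\lambda,\omega}$ into $-H_{-\lambda,\omega}$, so we fix $\lambda>0$. The constants $K,c>0$ and $\kappa\in(0,1)$ depend only on $\lambda$ and may change from line to line. We write $X\asymp Y$ if $cY\le X\le KY$, for numbers as well as for Hermitian matrices.

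Let $\sigma$ be the substitution $1\mapsto10$, $0\mapsto1$, and put $s_j=\sigma^j(0)$. Then $s_{j+1}=\sigma^j(1)$ and $s_{j+2}=s_{j+1}s_j$. Every finite subword of an element of $\Omega$ occurs in $s_N$ for all large $N$. For a word $w=w_1\ldots w_k$ put
$$M(w)=T(w_k)\cdots T(w_1),\qquad T(a)=\begin{pmatrix}E-\lambda a&-1\\1&0\end{pmatrix}.$$
These matrices propagate the vectors $\vec u(n)=(u(n+1),u(n))^T$ of solutions at energy $E$. Let $x_j=\tr M(s_j)$, $x_{-1}=2$ and $p_j(E)=(x_{j+1},x_j,x_{j-1})$. Then $p_0(E)=(E-\lambda,E,2)$ and $p_{j+1}=\TT p_j$, where
$$\TT(x,y,z)=(xy-z,x,y).$$
The trace map $\TT$ is a diffeomorphism of the smooth real surface
$$S=\{x^2+y^2+z^2-xyz=4+\lambda^2\},$$
which contains the points $p_j(E)$. It preserves the area form $dx\wedge dy/(2z-xy)$ up to sign.

\begin{prop}{\rm \cite{s1}}
The sets $U_j=\{E\in\RR:\min(|x_j|,|x_{j+1}|)\le2\}$ are compact and decrease to $\Sigma$. There is a compact set $S_0\subset S$ such that $p_j(E)\in S_0$ whenever $E\in U_j$. An energy lies in $\Sigma$ if and only if $(p_j(E))_{j\ge0}$ is bounded.
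\end{prop}

\begin{prop}{\rm \cite{cas,dg,can}}
The set $\Lambda$ of points of $S$ with bounded two-sided orbit is a Cantor set. It is a locally maximal, transitive, hyperbolic set of $\TT$.
\end{prop}

We enlarge $S_0$ so that it contains a neighborhood of $\Lambda$, and we use the usual Markov structure of a surface horseshoe (cf.\ \cite[Appendix 2]{pt}, \cite[Section 2.1]{py}). There are finitely many small disjoint closed boxes $Q_a\subset S_0$ whose interiors cover $\Lambda$. They carry horizontal and vertical cone fields around the coordinate directions. If $\TT Q_a$ meets $Q_b$, we write $a\to b$. In this case $Q_a\cap\TT^{-1}Q_b$ is a vertical strip that avoids the vertical sides of $Q_a$, and it is mapped onto a horizontal strip in $Q_b$. The horizontal cones are strictly invariant and expanded under $D\TT$, and the vertical cones under $D\TT^{-1}$. The graph $a\to b$ is strongly connected.

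A \emph{horizontal curve} crosses a box from side to side and is tangent to the horizontal cones. Vertical curves are defined likewise; local stable manifolds are examples. A horizontal and a vertical curve in one box meet exactly once. By compactness there is $L_0$ such that
\begin{equation}\label{inbox}
\TT^ip\in S_0\ \text{ for } |i|\le L_0\quad\Longrightarrow\quad p\in\textstyle\bigcup_aQ_a .
\end{equation}

Next consider the pairs $A_1,A_0\in SL(2,\RR)$ with $(\tr A_1,\tr A_0,\tr A_0^{-1}A_1)\in S$. Their commutator has trace $2+\lambda^2$, so they have no common eigenvector. By the classical theory of trace coordinates \cite{gol}, these pairs form a principal bundle over $S$ under conjugation by real matrices of determinant $\pm1$, taken modulo $\pm I$. Choose a section $(A_1(p),A_0(p))$ that is bounded on $S_0$ and smooth on each box. For $p,\TT p\in S_0$ there is then a real matrix $G(p)$, $|\det G|=1$, with
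$$G(p)^{-1}\,(A_0A_1,A_1)(p)\,G(p)=(A_1,A_0)(\TT p).$$
It is bounded, and we choose its sign so that it is smooth on each vertical strip.

Finally we pass to finite rings. Let $q=|s_N|$. Let $H_N$ be the operator whose potential is $q$-periodic and equals $\lambda s_N$ on $\{1,\ldots,q\}$, acting on the functions with $f(n+q)=if(n)$. Norms are taken over one period. The eigenvalues of $H_N$ are simple and are the zeros of $x_N$, so they lie in $U_N$. We denote normalized eigenfunctions by $\psi_E$.

For fixed $t$, approximate $e^{-itx}$ uniformly by polynomials. A matrix element of a polynomial in $H_{\lambda,\omega}$ depends only on a finite subword of $\omega$, and this subword occurs in $s_N$ for large $N$. Hence
\begin{equation}\label{ring}
\sup_{\omega,n,n'}|\langle\delta_{n'},e^{-itH_{\lambda,\omega}}\delta_n\rangle|\le\liminf_{N\to\infty}\max_{0\le n,n'<q}\Big|\sum_Ee^{-itE}\psi_E(n')\overline{\psi_E(n)}\Big|.
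\end{equation}

\section{Partitions}\label{part}
In this section we attach to each site a sequence of bases for the solutions, one for each level of the hierarchy.

\begin{definition}
For $j\le N$, the $j$-partition of $s_N=\sigma^j(s_{N-j})$ is its decomposition into the blocks $\sigma^j(1)$ and $\sigma^j(0)$, called $j$-blocks. The $j$-block of a site $n\in\{0,\ldots,q-1\}$ is the one that contains the letter number $n+1$. We let $d_j(n)\le n$ be the number of letters that precede this block.
\end{definition}

If $p_j(E)\in S_0$, there is a real matrix $\Phi_j(E)$ with $|\det\Phi_j|=1$, unique up to sign, such that $\Phi_j^{-1}M(\sigma^j(e))\Phi_j=A_e(p_j)$ for $e=0,1$. Let $w$ consist of the letters number $d_j(n)+1,\ldots,n$ of $s_N$, and define
$$F^n_j(E)=M(w)\Phi_j(E),\qquad C^n_{k,j}=(F^n_k)^{-1}F^n_j\quad(k\le j).$$
A $(j+1)$-block is either $\sigma^j(1)\sigma^j(0)$ or $\sigma^j(1)$. Therefore
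\begin{equation}\label{cocycle}
C^n_{j,j+1}=\pm A_1(p_j)^{e_j}\,G(p_j),
\end{equation}
where $e_j\in\{0,1\}$ depends on the site but not on the energy. So these matrices and their inverses are bounded. We often drop the index $n$, since \emph{all estimates will be uniform in $n$}.

For a word $w$ with prefixes $w^{(0)}=\emptyset,w^{(1)},\ldots$, define the Gram matrix
$$\Gamma(w)=\sum_{k=0}^{|w|-1}M(w^{(k)})^T\begin{pmatrix}1&0\\0&0\end{pmatrix}M(w^{(k)}).$$
For a solution $u$, the number $\vec u(0)^*\Gamma(w)\vec u(0)$ is its squared norm over $w$. With $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, differentiation in $E$ gives
\begin{equation}\label{deriv}
M(w)'=-M(w)J\,\Gamma(w).
\end{equation}
Put $\Gamma^e_j=\Phi_j^T\Gamma(\sigma^j(e))\Phi_j$ and $\rho_j(E)=|p_j'(E)|$. Splitting a $j$-block of type $e$ into $k$-blocks, we obtain
\begin{equation}\label{gram}
\Gamma^e_j=\sum (C^n_{k,j})^T\,\Gamma^{e'}_k\,C^n_{k,j}.
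\end{equation}
The sum has one term for each of these $k$-blocks, with $e'$ its type and $n$ any of its sites.

\begin{lemma}\label{growth}
Let $5\le k\le j\le N$ and $E\in U_j$.

{\rm (i)} $\Gamma^0_j\asymp\Gamma^1_j\asymp\rho_jI$ and $\rho_j\asymp\rho_{j-1}$. If $|x_j|\le2$, then $|x_j'|\asymp\rho_j$.

{\rm (ii)} $\|C_{k,j}\|^2\le K\kappa^{j-k}\rho_j/\rho_k$. In particular, $\rho_j\ge c\kappa^{-j}$.
\end{lemma}
\begin{proof}
(i) Put $g_j=\|\Gamma_j^0\|+\|\Gamma_j^1\|$. By (\ref{cocycle}) and (\ref{gram}), $g_j\asymp g_{j-1}$.

Let $(A_1,A_0)$ be a pair without common eigenvector, and let $P_0,P_1$ be positive semidefinite matrices, not both zero. Let $w$ be $s_5=10110101$ or $s_6$, which begins with $s_5$. Let $W_k$ be the product of the $A_e$ along $w^{(k)}$. We claim that $\sum_kW_k^TP_{w_{k+1}}W_k$ is positive definite. Otherwise there is $v\ne0$ with $W_kv\in\ker P_{w_{k+1}}$ for all $k$. If $P_1\neq0$, its kernel is a line, and the subwords $11$ and $101$ show that $A_1$ and $A_0A_1$ fix this line. If $P_0\ne0$, the subwords $010$ and $0110$ show that $A_1A_0$ and $A_1^2A_0$ fix $\ker P_0$. In both cases there is a common eigenvector, which proves the claim. By compactness and (\ref{gram}) with $k=j-5$, we get $\Gamma^e_j\asymp g_jI$.

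By (\ref{deriv}), $|x_{j+e}'|=|\tr(A_e(p_j)J\Gamma^e_j)|$. Hence $\rho_j\le Kg_j$. If $|\tr A|\le2$, the symmetric part of $AJ$ is semidefinite, since its determinant is $1-(\tr A)^2/4$. It vanishes only for $A=\pm I$, and our matrices stay away from $\pm I$ by compactness. So $|x_{j+e}'|\ge cg_j$ whenever $|x_{j+e}|\le2$. On $U_j$ this holds for at least one $e$. Thus $\rho_j\asymp g_j$, and (i) follows.

(ii) Every $(i+2)$-block contains at least two $i$-blocks. For $i\ge5$, all terms of the corresponding sum (\ref{gram}) are comparable to $\rho_iI$. So each term is at most $\kappa^2$ times the sum. Iterating along the blocks of the site $n$, we obtain $c\rho_k\,C_{k,j}^TC_{k,j}\le K\kappa^{j-k}\rho_jI$. The last assertion follows from $\|C_{5,j}\|\ge1$.
\end{proof}

The next lemma converts this into spectral information. It is a matrix version of the Jitomirskaya--Last inequality \cite{jl}; compare also \cite{dkl}.

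\begin{lemma}\label{poisson}
Let $5\le j\le N-4$ and $E_0\in U_j$. Put $F=F_j^n(E_0)$ and $\rho=\rho_j(E_0)$. Then, with the sum taken over the eigenvalues of $H_N$,
$$\sum_E\frac{\vec\psi_E(n)\vec\psi_E(n)^*}{1+\rho^2(E-E_0)^2}\asymp\rho^{-1}FF^T.$$
\end{lemma}
\begin{proof}
Let $F(k)$, $k\in\ZZ$, be the matrix solution at energy $E_0$ with $F(n)=F$, and let $\varphi(k)^T$ be its second row. Let $I_0$ be the set of positions of the $j$-block of $n$, and let $I_\pm$ be those of its two neighbors on the ring. These three blocks fill less than a period. By Lemma \ref{growth}, $\sum\varphi(k)\varphi(k)^T\asymp\rho I$ on each of them.

Given $f$, put $h=(H_N-E_0)f$ and $y(k)=F(k)^{-1}\vec f(k)$. Variation of constants gives, with a fixed sign,
$$f(k)=\varphi(k)^Ty(k),\qquad y(k)-y(k-1)=\pm h(k)J\varphi(k).$$
So $|y(k)-y(n)|\le K\rho^{1/2}\|h\|$ on $I_0$, and hence $\|f\|\ge c\rho^{1/2}|y(n)|-K\rho\|h\|$.

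Conversely, let $y_0\in\CC^2$. Take $h(k)=\varphi(k)^T\zeta_\pm$ on $I_\pm$ and $h=0$ elsewhere. We can choose $\zeta_\pm$, with $|\zeta_\pm|\le K|y_0|/\rho$, so that $y$ moves from $0$ to $y_0$ along $I_-$ and back to $0$ along $I_+$. The resulting $f$ is supported in the three blocks, and it satisfies $\|f\|^2+\rho^2\|h\|^2\le K\rho|y_0|^2$.

Write $\mathcal A=1+\rho^2(H_N-E_0)^2$ and $\mathcal Lf=y(n)$. We have shown that
$$\langle y_0,(\mathcal L\mathcal A^{-1}\mathcal L^*)^{-1}y_0\rangle=\min\{\langle f,\mathcal Af\rangle:\mathcal Lf=y_0\}\asymp\rho|y_0|^2 .$$
Thus $\mathcal L\mathcal A^{-1}\mathcal L^*\asymp\rho^{-1}I$, which is the assertion.
\end{proof}

\section{Self-similarity of the eigenfunctions}\label{self}
If $E\in\Sigma$, then $p_0(E)$ lies on a stable manifold of $\Lambda$. Since $\rho_j(E)\to\infty$, the line $p_0(\RR)$ crosses it transversally; this was first proved in \cite{dgy}. By the inclination lemma and compactness, there are $j_0\ge\max(5,L_0)$ and finitely many disjoint compact intervals whose interiors cover $\Sigma$ and which are mapped by $p_{j_0}$ onto horizontal curves.

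\begin{definition}
These intervals are the cylinders of level $j_0$. If $B$ is a cylinder of level $j$ with $p_j(B)\subset Q_a$ and $a\to b$, then $\{E\in B:p_{j+1}(E)\in Q_b\}$ is a cylinder of level $j+1$, called a child of $B$. The word of $B$ lists the boxes containing $p_{j_0}(B),\ldots,p_j(B)$. Its orientation is the direction in which $p_j$ crosses the last box. Two cylinders are $m$-related if they have the same level and orientation and their words end in the same $m+1$ letters.
\end{definition}

For each $a$ fix an infinite path in the graph that starts at $a$. For a cylinder $B$ of level $j$, let $E_B\in B\cap\Sigma$ be the energy that follows the chosen path from time $j$ on. Put
$$r_B=1/\rho_j(E_B).$$
We take $\Phi_{j_0}$ smooth on the cylinders of level $j_0$, and fix the later signs so that (\ref{cocycle}) holds with a plus sign.

For a closed path $v$ in the graph, let $\chi(v)$ be the logarithm of the modulus of the expanding eigenvalue of the corresponding periodic orbit. The following distortion estimates are of a standard kind.

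\begin{prop}\label{dist}
Let $B$ be a cylinder of level $j$.

{\rm (i)} $|B|\asymp r_B\asymp\operatorname{dist}(E_B,\RR\setminus B)$, and $r_D\asymp r_B$ for each child $D$. For $E\in B$ and $j_0\le i\le j$ we have $\rho_i(E)\asymp\rho_i(E_B)$ and $|p_i(E)-p_i(E_B)|\le Kr_B\rho_i(E_B)$.

{\rm (ii)} Let $B'$ be $m$-related to $B$, and let $E\in B$, $E'\in B'$ and $l\ge j$. Suppose that $p_i(E)$ and $p_i(E')$ lie in the same box for $j\le i\le l$, and on one vertical curve for $i=l$. Then
\begin{align}
|p_i(E)-p_i(E')|&\le K\kappa^{m+i-j}&&(j-m\le i\le l),\label{d1}\\
|p_i(E)-p_i(E')|&\le K\kappa^m\rho_j(E)/\rho_i(E)&&(j\le i\le l),\label{d2}\\
|r_Bp_l'(E)-r_{B'}p_l'(E')|&\le K\kappa^mr_B\rho_l(E),\label{d3}\\
\Big|\frac{E-E_B}{r_B}-\frac{E'-E_{B'}}{r_{B'}}\Big|&\le K\kappa^m.\label{d4}
\end{align}

{\rm (iii)} Suppose that the word of $B$ contains a power of a closed path $v$. Insert one more copy of $v$ at a place that has at least $k$ letters of this power on each side. Then $-\log r_B$ increases by $\chi(v)+O(\kappa^k)$.
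\end{prop}
\begin{proof}
By the cone conditions, two orbits that share their boxes during $k$ steps before and after a given time are $O(\kappa^k)$-close at that time. The same holds for the directions of horizontal vectors carried along these orbits, and hence for the quantities $\log(\rho_{i+1}/\rho_i)$. Summing over $i$ shows that horizontal expansions along a common itinerary are comparable. It also gives (i) and (iii).

In (ii), the two points are joined by an arc of a vertical curve at each time between $j-m$ and $l$. This gives (\ref{d1}). Area is preserved and the cones are transverse, so the contraction of this arc is comparable to the inverse of the horizontal expansion. This gives (\ref{d2}). With $k=j-\lfloor m/2\rfloor$, write
$$r_B\rho_l(E)=\frac{\rho_l(E)}{\rho_k(E)}\cdot\frac{\rho_k(E)}{\rho_k(E_B)}\cdot\frac{\rho_k(E_B)}{\rho_j(E_B)}.$$
The middle factor is $1+O(\kappa^m)$, after increasing $\kappa$. The outer factors agree with their primed versions up to factors $1+O(\kappa^m)$. The tangent directions are $O(\kappa^m)$-close and equally oriented, so (\ref{d3}) follows. Finally, $(E-E_B)/r_B$ is the integral of $(r_B\rho_j)^{-1}$ with respect to arc length along $p_j(B)$. Compare it with the integral along $p_j(B')$, using (\ref{d3}) with $l=j$ at points of equal horizontal coordinate. This gives (\ref{d4}).
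\end{proof}

\begin{lemma}\label{coding}
There are $L$ and finitely many disjoint vertical curves with the following property. For large $N$, the eigenvalues of $H_N$ are exactly the energies $E$ that lie in a cylinder of level $N-L$ and have $p_{N-L}(E)$ on one of these curves.
\end{lemma}
\begin{proof}
Let $Z$ be the circle $S\cap\{y=0\}$. Let $Z_0\subset Z$ be the compact set of accumulation points, as $N\to\infty$, of the points $p_N(E)$ with $E$ an eigenvalue of $H_N$. For large $N$ these eigenvalues lie in cylinders of level $j_0$, because $U_N$ decreases to $\Sigma$. By (\ref{inbox}) they lie in cylinders of level $N-L_0$. Hence each point of $Z_0$ lies on an unstable manifold of $\Lambda$, whose tangent line is the limit of the lines spanned by $p_N'(E)$. By Lemma \ref{growth}, $|x_N'|\ge c|p_N'|$, so this line is transverse to $Z$.

Now apply the inclination lemma to $\TT^{-1}$. It gives $L\ge L_0$ and finitely many disjoint arcs of $Z$, whose interiors cover $Z_0$, that are mapped by $\TT^{-L}$ onto vertical curves. For large $N$, these arcs contain $p_N(E)$ for every eigenvalue $E$. Conversely, $p_N(E)\in Z$ means $x_N(E)=0$.
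\end{proof}

From now on $N$ is large, and we only consider cylinders with $r_B\ge N^{-2}$. Their level is $O(\log N)$. For such a cylinder of level $j$ define
$$u^B_E(n)=r_B^{-1/2}F^n_j(E_B)^{-1}\vec\psi_E(n),\qquad \Theta_B(E)=F^n_j(E_B)^{-1}F^n_j(E).$$
We will use two telescoping identities. Let $P$ and $\tilde P$ stand for the products $C$ at two energies, and put $\Delta_i=P_{i,i+1}^{-1}\tilde P_{i,i+1}$. With $i$ increasing from left to right,
\begin{equation}\label{tele}
\tilde P_{k,j}P_{k,j}^{-1}=\prod_{i=k}^{j-1}P_{k,i+1}\Delta_iP_{k,i+1}^{-1},\qquad
P_{k,j}^{-1}\tilde P_{k,j}=\prod_{i=k}^{j-1}P_{i+1,j}^{-1}\Delta_iP_{i+1,j}.
\end{equation}
By (\ref{cocycle}), $\Delta_i-I$ is bounded by $K$ times the distance of the two points $p_i$, as long as the itineraries agree. Note also that $\|P^{-1}\|=\|P\|$ for our matrices.

Apply the second identity to the energies $E_B$ and $E\in B$, with $k=j_0$. Proposition \ref{dist}(i) and Lemma \ref{growth}(ii) show that the $i$-th factor is $I+O(\kappa^{j-i})$. The initial discrepancy $F_{j_0}(E_B)^{-1}F_{j_0}(E)=I+O(r_B)$ contributes a factor $I+O(\kappa^{j-j_0})$ on the left. Consequently
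\begin{equation}\label{theta}
\|\Theta_B(E)^{\pm1}\|\le K\qquad(E\in B),
\end{equation}
and $\Theta_B(E)$ equals the product of the last $k'$ factors up to an error $O(\kappa^{k'})$.

\begin{lemma}\label{mass}
{\rm (i)} $\sum_{E\in B}u^B_E(n)u^B_E(n)^*\asymp I$.

{\rm (ii)} There is $\gamma_0>0$ such that $\sum_{E\in B\cap Y}|u^B_E(n)|^2\le K(|Y|/r_B)^{\gamma_0}$ for each interval $Y$ with $N^{-2}\le|Y|\le r_B$.
\end{lemma}
\begin{proof}
(i) Write $u_E=u_E^B(n)$, and evaluate $\rho$ and $C$ at $E_B$. For $j\le l\le N-4$, Lemma \ref{poisson} gives
$$\Pi_l:=\sum_E\frac{u_Eu_E^*}{1+\rho_l^2(E-E_B)^2}\asymp\frac{\rho_j}{\rho_l}\,C_{j,l}C_{j,l}^T .$$
The case $l=j$ yields the upper bound. By Lemma \ref{growth}(ii), $\Pi_l\ge c\kappa^{j-l}(\rho_j/\rho_l)^2I$. Eigenvalues outside $B$ satisfy $|E-E_B|\ge c/\rho_j$, so their contribution to $\Pi_l$ is at most $K(\rho_j/\rho_l)^2\Pi_j\le K(\rho_j/\rho_l)^2I$. Taking $l-j$ to be a large constant, we obtain the lower bound.

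(ii) Pick an eigenvalue $E_0\in B\cap Y$, and let $l\ge j$ be minimal with $\rho_l(E_0)|Y|\ge1$. Then $\rho_l(E_0)|Y|\le K$, $l=O(\log N)$ and $l-j\ge c\log(r_B/|Y|)-K$. By Lemma \ref{poisson} at $E_0$ and (\ref{theta}), the sum is at most
$$K\,r_B^{-1}\rho_l(E_0)^{-1}\|C_{j,l}(E_0)\|^2\le K\kappa^{l-j}.$$
This proves (ii).
\end{proof}

Let $B$ and $B'$ be $m$-related. By Lemma \ref{coding} there is a bijection $E\mapsto E'$ between the eigenvalues in $B$ and those in $B'$. Corresponding eigenvalues have the same itinerary from time $j$ to time $N-L$, and they end on the same vertical curve. The descendants of $B$ and $B'$ correspond in the same way, and corresponding descendants are again $m$-related.

\begin{lemma}\label{copy}
The phases of the $\psi_E$ can be chosen so that, for all $m$-related cylinders, all corresponding eigenvalues and all sites $n$,
$$|u^{B'}_{E'}(n)-u^B_E(n)|\le K\kappa^m|u^B_E(n)|.$$
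\end{lemma}
\begin{proof}
Put $l=N-L$, so that $s_N=\sigma^l(s_L)$. On each curve of Lemma \ref{coding}, the product of the matrices $A_e(p)$ along $s_L$ has trace zero. Choose an eigenvector $v(p)$ for its eigenvalue $i$ that is smooth along the curve and satisfies $|\operatorname{Im}(\bar v_1v_2)|=1$.

The vector $\xi=\Phi_lv(p_l)$ has the same normalization and satisfies $M(s_N)\xi=i\xi$. Write $\xi=W(1,-i)^T$ with $W$ real. Then $|\det W|=1$ and $M(s_N)=WJW^{-1}$, so $\operatorname{Re}(\xi\xi^*)=WW^T=\pm M(s_N)J$. By (\ref{deriv}), $\xi^*\Gamma(s_N)\xi=|x_N'|$. We may therefore set $\vec\psi_E(0)=|x_N'(E)|^{-1/2}\xi$. This gives
\begin{equation}\label{product}
u^B_E(n)=\big(r_B|x_N'(E)|\big)^{-1/2}\;\Theta_B(E)\;C_{j,l}(E)\;v_n(p_l(E)),
\end{equation}
where $v_n(p)$ is $v(p)$ multiplied by the product of the $A_e(p)$ along a prefix of $s_L$ determined by $n$. We compare the factors for $E$ and $E'$.

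We have $x_N'=d(y\circ\TT^L)\,p_l'$ and $|x_N'|\asymp\rho_l$. By (\ref{d1}) and (\ref{d3}), the scalar factors agree up to a factor $1+O(\kappa^m)$.

By (\ref{d2}) and Lemma \ref{growth}(ii), for $j\le i\le l$,
\begin{equation}\label{bunch}
\|C_{j,i}(E)\|^2\,|p_i(E)-p_i(E')|\le K\kappa^{m+i-j}.
\end{equation}
So the first identity in (\ref{tele}) gives $C_{j,l}(E')=(I+O(\kappa^m))\,C_{j,l}(E)$. Moreover, $v_n(p_l(E'))=(I+\mathcal E)\,v_n(p_l(E))$ with $\|\mathcal E\|\le K|p_l(E)-p_l(E')|$. By (\ref{bunch}), conjugating $\mathcal E$ by $C_{j,l}(E)$ leaves an error $O(\kappa^m)$.

Up to $O(\kappa^{k'})$, the matrix $\Theta_B(E)$ is a function of the points $p_i(E)$ and $p_i(E_B)$ with $j-k'\le i<j$, and its Lipschitz constant is at most $K^{k'}$. Apply (\ref{d1}) to the pairs $E,E'$ and $E_B,E_{B'}$. We get $\|\Theta_{B'}(E')-\Theta_B(E)\|\le K\kappa^{k'}+K^{k'+1}\kappa^{m-k'}$. Choose $k'=\lfloor cm\rfloor$ with $c$ small, and increase $\kappa$. In view of (\ref{theta}), the lemma follows from (\ref{product}).
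\end{proof}

\noindent{\it Remark.} Inequality (\ref{bunch}) is a fiber-bunching condition, and its use follows the construction of holonomies for linear cocycles in \cite{bgv}. Here it is not an assumption. The partitions supply it at every coupling.

\section{The time scales}\label{scales}
We now show that related cylinders occur in many different sizes. Let $s>4$ solve $s^2-3s=4+\lambda^2$, and let $a,b$ be the real numbers with $a+b=ab=s$. Then $p_*=(b,a,b)\in\Lambda$ has period two. By Moser's theorem \cite{mos}, the area-preserving map $\TT^2$ has the form
\begin{equation}\label{moser}
(\xi,\eta)\mapsto\big(\xi\,\ell(\xi\eta),\ \eta/\ell(\xi\eta)\big),\qquad |\ell(0)|>1,
\end{equation}
in suitable analytic coordinates near $p_*$. Leclerc \cite{lec} used the nonlinearity of the trace map at a point of period two when the coupling is small. The following computation covers all couplings.

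\begin{lemma}\label{birk}
$\ell(0)>1$ and $\ell'(0)\neq0$.
\end{lemma}
\begin{proof}
Write $\ell=\nu^2$ and $\tau=\nu+\nu^{-1}$, so that $\tau^2=\ell+2+\ell^{-1}$. Write orbits as $(y_{j+1},y_j,y_{j-1})$. By (\ref{moser}) there are analytic functions $X,Y$ with $X(0,0)=a$ and $Y(0,0)=b$ such that $y_j=X(\nu^j\xi,\nu^{-j}\eta)$ for even $j$ and $y_j=Y(\nu^j\xi,\nu^{-j}\eta)$ for odd $j$. The recursion $y_{j+2}+y_{j-1}=y_{j+1}y_j$ gives
\begin{equation}\label{rec}
y_2+y_{-2}=(y_0-1)(y_1+y_{-1}),\qquad y_2-y_{-2}=(y_0+1)(y_1-y_{-1}).
\end{equation}

{\it First order.} The coefficients $X_1,Y_1$ of $\xi$ are not both zero. They satisfy
$$(\tau^2-2-2b)X_1=(a-1)\tau Y_1,\qquad \tau X_1=(a+1)Y_1 .$$
So $\tau(0)^2=(a+1)(b+1)=2s+1$, and $\ell(0)>1$. The coefficients of $\eta$ satisfy the same equations. Take $\nu>0$, and rescale $\xi$ and $\eta$ so that in both cases $X_1=\sqrt{a+1}$ and $Y_1=\sqrt{b+1}$.

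{\it Second order.} The coefficients $X_2,Y_2$ of $\xi^2$ satisfy
\begin{align*}
(4s^2-4s-1-2b)X_2-(a-1)(2s-1)Y_2&=2s+1,\\
(2s-1)X_2-(a+1)Y_2&=1 .
\end{align*}
Hence
$$X_2=\frac{2s+a}{2s(2s-3)},\qquad Y_2=\frac{2s+b}{2s(2s-3)}.$$
For the coefficients $X_0,Y_0$ of $\xi\eta$, the first equation in (\ref{rec}) and the equation of $S$ give, respectively,
\begin{align*}
(1-b)X_0+(1-a)Y_0&=2s+1,\\
(2a-b^2)X_0+(4b-2s)Y_0&=6s^2-3s-6-(2s+1)a .
\end{align*}
Subtracting $b+3$ times the first of these from the second, we find
$$(2s-3)(X_0+Y_0)=4s^2-10s-9 .$$

{\it Third order.} Let $\xi\hat X$ and $\xi\hat Y$ collect the terms $\xi(\xi\eta)^k$ of $X$ and $Y$, and put $h=\xi\eta$. Modulo $h^2$, (\ref{rec}) gives
\begin{align*}
(\tau^2-2-2b)\hat X-(a-1)\tau\hat Y&=h\,[2X_1Y_0+\tau X_0Y_1+(2s-1)X_1Y_2+\tau X_2Y_1],\\
\tau\hat X-(a+1)\hat Y&=h\,[X_0Y_1+\tau X_1Y_2-X_2Y_1].
\end{align*}
Multiply the first line by $a+1$ and subtract $(a-1)\tau$ times the second. The left side becomes $2(\tau^2-2s-1)\hat X$. Using $\tau(0)Y_1=(b+1)X_1$, we obtain
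\begin{align*}
(\tau^2)'(0)&=(a+1)Y_0+(b+1)X_0+(2s-a)Y_2+(2s-b)X_2\\
&=2\,\frac{4s^2-10s-9}{2s-3}-(2s+1)+\frac{4s-1}{2s-3}=\frac{4(s^2-3s-4)}{2s-3}=\frac{4\lambda^2}{2s-3}.
\end{align*}
This is not zero, so $\ell'(0)\ne0$.
\end{proof}

\begin{lemma}\label{dense}
Let $0<\delta<1/2$ and let $B$ be a cylinder. There are cylinders $B_0,\ldots,B_I\subset B$, at most $K\delta^{-2}$ levels below $B$, which are pairwise $m$-related with $m\ge1/\delta$, and such that every $\zeta\in[1,2]$ is within $K\delta$ of one of the ratios $r_{B_i}/r_{B_0}$.
\end{lemma}
\begin{proof}
Let $w$ be the closed path of length two that belongs to $p_*$. Choose a closed path $v$ of even length, with the same base point, that is not a power of $w$. Put $v_n=w^nv$ and $\ell_0=\ell(0)$.

As $n\to\infty$, the periodic orbit of $v_n$ approaches a transverse homoclinic orbit of $p_*$. In the coordinates (\ref{moser}), this orbit leaves the chart from a point $(\xi_*,0)$ and returns to a point $(0,\eta_*)$, where $\xi_*\eta_*\neq0$. Let $g$ be the iterate of $\TT^2$ that describes this excursion. By transversality, the upper left entry $g_{11}$ of $Dg(\xi_*,0)$ is not zero.

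Between two excursions the periodic orbit makes $k=n+{\rm const}$ steps in the chart, with $h=\xi\eta=\xi_*\eta_*\ell_0^{-k}(1+o(1))$. It leaves from a point within $O(\ell_0^{-k})$ of $(\xi_*,0)$. The derivative of these $k$ steps has upper left entry $\ell(h)^k(1+kh\ell'(h)/\ell(h))$, and its other entries are $O(k\ell_0^{-k})$. Multiplying by $Dg$ and taking the trace, we find
$$\chi(v_n)=k\log\ell_0+\log|g_{11}|+\Big(\frac{2\xi_*\eta_*\ell'(0)}{\ell_0}+o(1)\Big)k\ell_0^{-k}.$$
By Lemma \ref{birk}, the numbers $D_n=\chi(v_{n+1})-\chi(v_n)-\chi(w)$ satisfy $|D_n|\asymp n\ell_0^{-n}$ for large $n$. Choose $n\le K\log(1/\delta)$ with $|D_n|\asymp\delta$.

Let $I$ be minimal with $2I|D_n|\ge\log2$, and let $l=\lceil1/\delta\rceil$. Extend the word of $B$ by a shortest path to the base point of $w$, and then by
$$v_n^{\,l+2(I-i)}\;w^{\,l+2(I-i)}\;v_{n+1}^{\,l+2i},\qquad 0\le i\le I .$$
These words all have the same length, which is at most $K\delta^{-2}$, and they end in $v_{n+1}^{\,l}$. The exponents differ by even numbers, so the resulting cylinders $B_i$ have the same orientation. By Proposition \ref{dist}(iii),
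$$\log(r_{B_i}/r_{B_0})=-2iD_n+O(I\kappa^{l/2})=-2iD_n+O(\delta).$$
If $D_n>0$, reverse the numbering. The lemma follows.
\end{proof}

\section{Decay of the propagator}\label{decay}
Fix $t>0$, a large $N\ge t$ and two sites $n,n'$. For a cylinder $D$ define
$$\phi(D,t)=\Big\|\sum_{E\in D}e^{-itE}\,u^D_E(n')\,u^D_E(n)^*\Big\|.$$
We begin with a quantitative form of Wiener's theorem.

\begin{lemma}\label{wiener}
There is $\gamma_1>0$ such that $\int_1^2\phi(D,\zeta t)^2\,d\zeta\le K(tr_D)^{-\gamma_1}$ whenever $tr_D\ge1$.
\end{lemma}
\begin{proof}
Put $a_E=|u_E^D(n)|\,|u_E^D(n')|$. By Lemma \ref{mass}(i), $\sum_{E\in D}a_E\le K$. Passing to the Hilbert--Schmidt norm, we bound the integral by
$$K\sum_{E,\tilde E\in D}a_Ea_{\tilde E}\min\big(1,(t|E-\tilde E|)^{-1}\big).$$
The pairs with $|E-\tilde E|>r_D(tr_D)^{-1/2}$ contribute at most $K(tr_D)^{-1/2}$. By Lemma \ref{mass}(ii) and the Cauchy--Schwarz inequality, the other pairs contribute at most $K(tr_D)^{-\gamma_0/4}$.
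\end{proof}

Let $\mu_n(Y)=\sum_{E\in Y}|\psi_E(n)|^2$. For a cylinder $B$ of level $j$, let $f_B^n$ be the second row of $F^n_j(E_B)$. Then $\psi_E(n)=r_B^{1/2}f_B^n\,u_E^B(n)$. So Lemma \ref{mass}(i) gives, for any set $Y$,
\begin{equation}\label{mu}
\mu_n(B)\asymp r_B|f^n_B|^2,\qquad \frac{\mu_n(Y\cap B)}{\mu_n(B)}\le K\sum_{E\in Y\cap B}|u_E^B(n)|^2 .
\end{equation}
If $D$ is a child of $B$, then $|f_D^n|\asymp|f_B^n|$ by (\ref{cocycle}) and (\ref{theta}). Hence
\begin{equation}\label{share}
\mu_n(D)\ge c\,\mu_n(B).
\end{equation}

Let $\eps>0$ be small. Put $R=\eps^{-K_1}$ and $\delta=\eps^2/R$, where $K_1=4/\gamma_1$. Call a cylinder $D$ \emph{good} if $1\le tr_D\le R$ and $\phi(D,t)\le\eps$. Let $\mathcal X$ be the set of eigenvalues that lie in no good cylinder.

By Proposition \ref{dist}(i) and (\ref{share}), there is $c_1=\exp(-K\delta^{-2})$ with the following property. If $D$ is a descendant of $B$ within the number of levels allowed in Lemma \ref{dense}, then $r_D>c_1r_B$ and $\mu_n(D)\ge c_1\mu_n(B)$.

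\begin{lemma}\label{step}
If $tr_B\ge R/c_1$, then one of the cylinders $B_i$ of Lemma \ref{dense} satisfies $\mu_n(\mathcal X\cap B_i)\le\eps\,\mu_n(B_i)$.
\end{lemma}
\begin{proof}
We have $tr_{B_0}>R$. Along each branch below $B_0$, stop at the first cylinder $D$ with $tr_D\le R/4$. These cylinders partition the eigenvalues in $B_0$, and they satisfy $tr_D\ge cR$. Give $D$ the weight $W_D=\sum_{E\in D}|u^{B_0}_E(n)|^2$, so that $\sum W_D\le K$. By Lemma \ref{wiener} and Chebyshev's inequality, there is $\zeta\in[1,2]$ with
\begin{equation}\label{cheb}
\sum_{D:\ \phi(D,\zeta t)>\eps/2}W_D\le K\eps^{-2}R^{-\gamma_1}=K\eps^2 .
\end{equation}
Choose $i$ with $|r_{B_i}/r_{B_0}-\zeta|\le K\delta$, and note that $\kappa^m\le K\delta$.

Let $D'\subset B_i$ correspond to $D$. By (\ref{d3}), applied to $E_D$ and $E_{D'}$, we have $r_{D'}/r_D=\zeta+O(\delta)$. In particular, $1\le tr_{D'}\le R$. By (\ref{d4}) for the pair $D,D'$, corresponding eigenvalues satisfy
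$$|t(E'-E_{D'})-\zeta t(E-E_D)|\le KR\delta .$$
Together with Lemmas \ref{mass} and \ref{copy}, this gives
$$|\phi(D',t)-\phi(D,\zeta t)|\le KR\delta=K\eps^2\le\eps/2 .$$
So $D'$ is good unless $D$ occurs in (\ref{cheb}). By (\ref{mu}) and Lemma \ref{copy} for the pair $B_0,B_i$, we conclude that $\mu_n(\mathcal X\cap B_i)\le K\eps^2\mu_n(B_i)$. For small $\eps$ this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By taking adjoints we may assume $t>0$. For $T\ge1$ let $\beta(T)$ be the supremum of $\mu_n(\mathcal X\cap B)/\mu_n(B)$ over all $t,N,n,n'$ as above and all cylinders $B$ with $tr_B\ge T$.

Let $T\ge R/c_1$ and $tr_B\ge T$. Split $B$ into its descendants at the level of the $B_i$. Each of them has $tr_D\ge c_1T$. By Lemma \ref{step}, one of them has relative mass at least $c_1$ and contains a proportion at most $\eps$ of $\mathcal X$. Therefore
$$\beta(T)-\eps\le(1-c_1)\max\big(\beta(c_1T)-\eps,\,0\big).$$
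Iterating $k=\lceil c_1^{-1}\log(1/\eps)\rceil$ times, we obtain $\beta(T)\le2\eps$ for $T\ge Rc_1^{-k}$. We apply this to the cylinders of level $j_0$. By the choice of $R$, $\delta$ and $c_1$, there is a constant $K_2$ such that
$$\mu_n(\mathcal X)\le2\eps\qquad\text{whenever}\quad\log\log t\ge\eps^{-K_2}.$$

The maximal good cylinders are disjoint and contain all eigenvalues outside $\mathcal X$. For each of them, (\ref{mu}) gives
$$\Big|\sum_{E\in D}e^{-itE}\psi_E(n')\overline{\psi_E(n)}\Big|\le r_D|f_D^{n'}||f_D^n|\,\phi(D,t)\le K\eps\,\mu_{n'}(D)^{1/2}\mu_n(D)^{1/2}.$$
By the Cauchy--Schwarz inequality, the right side of (\ref{ring}) is thus at most $K\eps+\sqrt{2\eps}$. For large $t$ take $\eps=(\log\log t)^{-1/K_2}$. This proves the theorem with $\gamma=1/(2K_2)$; bounded times are absorbed into $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cons}]
For finitely supported vectors, the first limit follows from Theorem \ref{main}. It extends to $\ell^2(\ZZ)$ because the propagator is unitary and $\|\cdot\|_\infty\le\|\cdot\|_2$. Consequently the mass of $e^{-itH_{\lambda,\omega}}\psi$ in any finite set tends to zero, uniformly in $\omega$. This gives the second limit and the divergence of the moments. The Fourier transform of the density of states measure is the average of $\langle\delta_0,e^{-itH_{\lambda,\omega}}\delta_0\rangle$ over $\omega$, so it tends to zero as well.
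\end{proof}

\end{document}
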